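\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{pro}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\bu}{\bar u}
\newcommand{\br}{\bar\rho}
\newcommand{\bX}{\bar X}
\newcommand{\bM}{\bar M}
\newcommand{\Cs}{C^\infty_{0,\sigma}}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title[Finite energy solutions with vacuum]{Uniqueness and regularity of finite energy solutions to the inhomogeneous incompressible Navier--Stokes system in the exterior of a cylinder}
\author{Claude}
\date{Autonomous unpublished manuscript}

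\begin{abstract}
The inhomogeneous incompressible Navier--Stokes system in the exterior of a cylinder is shown to have exactly one axisymmetric weak solution for all axisymmetric data with bounded density and finite kinetic energy. Nothing is assumed about the vacuum set, the regularity of the density, or its behavior at infinity. The solution is strong for positive times and satisfies the energy equality. The same proof gives the uniqueness of Lions' weak solutions with arbitrary vacuum in bounded planar domains. The key ingredient is an estimate for the gradient of the relative displacement of two flows, which is combined with a duality argument.
\end{abstract}

\maketitle

\section{Introduction and main results}

A viscous incompressible fluid whose density varies from particle to particle, such as a mixture of immiscible liquids, is governed by
\begin{equation}\label{NS}
\left\{
\begin{aligned}
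&(\rho u)_t+\dv(\rho u\otimes u)-\Delta u+\nabla P=0,\\
&\rho_t+\dv(\rho u)=0,\qquad \dv u=0,
\end{aligned}
\right.\qquad\text{in }\Omega\times(0,\infty).
\end{equation}
Here $\rho\ge0$ is the density, $u$ the velocity and $P$ the pressure, and the viscosity has been scaled to one. The initial and boundary conditions are
\begin{equation}\label{IB}
(\rho,\rho u)|_{t=0}=(\rho_0,\rho_0u_0),\qquad u|_{\partial\Omega}=0 .
\end{equation}

For densities bounded away from zero, the classical theory of weak and strong solutions is presented in \cite{AKM}. With vacuum, global weak solutions of finite energy were constructed by Simon \cite{Si} and Lions \cite{Li}, and local strong solutions by Choe and Kim \cite{CK}. Lions asked whether his solutions are unique in two dimensions, as they are for constant density. Danchin and Mucha \cite{DM} proved well-posedness in bounded planar domains for bounded densities and $H^1$ velocities. For $L^2$ velocities and densities bounded away from zero, uniqueness is due to Hao, Shao, Wei and Zhang \cite{HSWZ2} in $\R^2$ and to H.~Wang \cite{Wa} in bounded domains. Violini \cite{Vi}, following \cite{SV}, proved uniqueness of solutions that are strong for $t>0$ when $u_0\in L^2(\R^2)$ and $\rho_0$ is the indicator function of a bounded Lipschitz domain. For a general density with vacuum, uniqueness at the energy level has remained open; see the discussion in \cite{Wa}.

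In three dimensions, large solutions can be constructed for axisymmetric flows that stay away from the axis. Unless stated otherwise, the domain in this paper is
\[
\Omega=\{x\in\R^3:\ r=(x_1^2+x_2^2)^{1/2}>1\}.
\]
The case of constant density goes back to Ladyzhenskaya \cite{La}. Guo, Wang and Xie \cite{GWX} obtained global axisymmetric strong solutions of \eqref{NS}--\eqref{IB} when $\rho_0-\rho_\infty\in L^{3/2}\cap H^2$ for a constant $\rho_\infty>0$, $u_0\in H^2\cap H^1_0$, and a compatibility condition holds. J.~Liu and M.~Liu \cite{LL}, who also allow a magnetic field and prove decay rates, removed the compatibility condition. They assume $0\le\rho_0\le\rho_\infty$, $\rho_0-\rho_\infty\in L^{3/2}\cap\dot H^1$ and $u_0\in H^1_{0,\sigma}$.

The goal of this paper is to keep only the two hypotheses under which weak solutions are defined, bounded density and finite energy, and to prove uniqueness among axisymmetric weak solutions. The difficulty is that $\nabla u$ need not lie in $L^1(0,T;L^\infty)$, while Ladyzhenskaya's inequality with the weight $\rho$ fails by a logarithm. We therefore compare the two flow maps instead of the two velocity fields. The key idea is to test each momentum equation with the displacement from its own flow to the other one. All error terms are then quadratic in the gradients of these displacements, although the flows are not known to be Lipschitz.

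We use the following notation. The norm of $L^p(\Omega)$ is $\|\cdot\|_p$, and $\dot u=u_t+u\cdot\nabla u$. A function or vector field is axisymmetric if it commutes with the rotations about the $x_3$-axis; swirl is allowed. Let $D^1_0\subset L^6$ be the closure of $C_0^\infty(\Omega)$ for the norm $\|\nabla a\|_2$. Let $\Cs$ consist of the divergence free fields in $C_0^\infty(\Omega)$. Its closures for the norms
\[
\|a\|_{H^1},\qquad \|\nabla a\|_2,\qquad \|\sqrt{\rho_0}\,a\|_2,\qquad \big(\|\nabla a\|_2^2+\|\sqrt{\rho_0}\,a\|_2^2\big)^{1/2}
\]
are denoted by $H^1_{0,\sigma}$, $V$, $L^2_\sigma(\rho_0)$ and $W$, respectively.

\begin{definition}\label{def}
Let $0\le\rho_0\le\rho^*$ and $u_0\in L^2_\sigma(\rho_0)$. A pair $(\rho,u)$ is a \emph{weak solution} if $0\le\rho\le\rho^*$, $u\in L^2(0,T;W)$ and $\sqrt\rho\,u\in L^\infty(0,T;L^2)$ for all $T>0$, the continuity equation holds in distributions with $\rho(0)=\rho_0$, and $z=u$, $z_0=u_0$ satisfy
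\begin{equation}\label{weak}
\int_0^\infty\!\!\int\big(\rho z\cdot(\varphi_t+u\cdot\nabla\varphi)-\nabla z:\nabla\varphi\big)+\int\rho_0z_0\cdot\varphi(0)=0
\end{equation}
for all divergence free $\varphi\in C_0^\infty(\Omega\times[0,\infty))$.
\end{definition}

No energy inequality is part of this definition. To describe the solution near $t=0$, put $\Gamma=\|\sqrt\rho\,\dot u\|_2+\|\nabla u\|_{H^1}+\|\nabla P\|_2$ and
\[
\omega(t)=\inf\big\{\|\sqrt{\rho_0}(u_0-a)\|_2^2+t\|\nabla a\|_2^2:\ a\in\Cs\text{ axisymmetric}\big\}.
\]
For axisymmetric data, averaging over rotations shows that $\omega(t)\to0$ as $t\to0$, and that $\omega(t)\le t\|\nabla u_0\|_2^2$ if $u_0\in W$. Clearly $\omega(t)\le\|\sqrt{\rho_0}u_0\|_2^2$.

\begin{theorem}\label{main}
Let $0\le\rho_0\le\rho^*$ and $u_0\in L^2_\sigma(\rho_0)$ be axisymmetric. Then \eqref{NS}--\eqref{IB} has exactly one axisymmetric weak solution. It has the following properties, where $C$ depends only on $T$, $\rho^*$ and a bound for the initial energies.

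{\rm(i)} The velocity lies in $H^1_{loc}((0,\infty);W)$, and $\rho\dot u-\Delta u+\nabla P=0$ almost everywhere. For every $t>0$,
\begin{equation}\label{energy}
\|\sqrt\rho\,u(t)\|_2^2+2\int_0^t\|\nabla u\|_2^2\,d\tau=\|\sqrt{\rho_0}u_0\|_2^2 .
\end{equation}
For almost every $t\le T$,
\begin{equation}\label{est}
t\|\nabla u\|_2^2+t^2\Gamma^2+\int_0^t\big(\|\nabla u\|_2^2+\tau\Gamma^2+\tau\|\nabla u\|_\infty^2+\tau^2\|\nabla\dot u\|_2^2\big)d\tau\le C\omega(t).
\end{equation}
Moreover, $t\|\nabla u(t)\|_2^2$ is bounded on $(0,\infty)$.

{\rm(ii)} The velocity has a flow $X_t$ of volume preserving homeomorphisms, and $\rho(t)\circ X_t=\rho_0$. If $\bu$ and $\bX_t$ correspond to axisymmetric data $(\rho_0,\bu_0)$, then for $t\le T$
\begin{equation}\label{stab}
\int_0^t\big\|\sqrt{\rho_0}\,(u\circ X_\tau-\bu\circ\bX_\tau)\big\|_2^2\,d\tau\le Ct\,\|\sqrt{\rho_0}(u_0-\bu_0)\|_2^2 .
\end{equation}
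\end{theorem}

The next result excludes competitors that are not axisymmetric.

\begin{theorem}\label{three}
Assume in addition that either $\omega(t)=O(t^\alpha)$ as $t\to0$ for some $\alpha>0$, or $\inf\rho_0>0$. Then the solution of Theorem \ref{main} is the only weak solution, axisymmetric or not, that satisfies the energy inequality, that is, \eqref{energy} with $\le$ for almost every $t$.
\end{theorem}

The same method answers Lions' question in bounded domains.

\begin{theorem}\label{plane}
Let $\Omega\subset\R^2$ be a bounded smooth domain. Then Theorem \ref{main} holds with the word ``axisymmetric'' deleted. In particular, the weak solution is unique for every $0\le\rho_0\in L^\infty(\Omega)$ and every $u_0\in L^2_\sigma(\Omega)$.
\end{theorem}

We add some comments on these statements.

\begin{remark}
Assuming $u_0\in L^2_\sigma(\rho_0)$ loses no generality. If only $\sqrt{\rho_0}u_0\in L^2$, then \eqref{weak} sees just the orthogonal projection of $u_0$ onto $L^2_\sigma(\rho_0)$. The space $W$ encodes the condition at infinity. It equals $H^1_{0,\sigma}$ for the densities in \cite{GWX,LL} and in Theorem \ref{plane}, and it equals $V$ if $\rho_0\in L^{3/2}$.
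\end{remark}

\begin{remark}
The condition $\omega(t)=O(t^\alpha)$, $0<\alpha\le1$, holds if $u_0\in D(A^{\alpha/2})$, where $A$ is the Stokes operator; take $a=e^{-tA}u_0$. So Theorem \ref{three} covers all the initial densities and velocities in \cite{GWX,LL}. For constant density, results of this kind are in \cite{BLNNT}. We do not know whether the symmetry can break when vacuum is present and $\omega$ decays more slowly than every power. The whole plane is not treated here.
\end{remark}

\begin{remark}
Several tools come from earlier work. Hoff \cite{Ho} compared two solutions through their flows and an adjoint problem, for compressible fluids with Lipschitz flows; Lagrangian coordinates are also the basis of \cite{DM}. The estimate of the pressure by Hardy--BMO duality follows \cite{De,LSZ}. The planar form of \eqref{est}, the role of $\sqrt t\,\nabla u\in L^2L^\infty$, and the duality estimate for the difference of two densities are from \cite{HSWZ1,HSWZ2}, and from \cite{Wa} in the presence of a boundary. The new part is Steps 2--4 in Section \ref{sec3}, which need neither a Lipschitz flow nor any information on the vacuum.
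\end{remark}

Section \ref{sec2} collects inequalities for axisymmetric functions and estimates for Stokes problems. Theorem \ref{main} is proved in Section \ref{sec3}, assuming the existence and the regularity of weak solutions. These two facts are established in Section \ref{sec4}, together with Theorems \ref{three} and \ref{plane}.

\section{Preliminaries}\label{sec2}

We write $A\lesssim B$ for $A\le CB$, with $C$ as in Theorem \ref{main}, and we set $(\nabla v)_{ij}=\partial_jv_i$. Densities and elements of $D^1_0$ are extended by zero to $\R^3$. Let $\chi_R=\chi(|x|/R)$ be a standard cutoff function. Let $B\subset\{r\ge1/2\}$ be a ball of radius $\mu\le1/4$, and let $D$ be the corresponding disc in the $(r,x_3)$-plane. For axisymmetric $F\ge0$ one has
\begin{equation}\label{ball}
\int_BF\,dx\lesssim\mu\int_DF\,dr\,dx_3 .
\end{equation}

\begin{lemma}\label{ineq}
{\rm(a)} If $\nabla q\in L^2(\Omega)$, then $\|q-c\|_6\lesssim\|\nabla q\|_2$ for some constant $c$.

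{\rm(b)} If $|F|$ is axisymmetric, then $\|F\|_4^2\lesssim\|F\|_2\|F\|_{H^1}$. If also $F\in D_0^1$, then $\|F\|_p\le C_p\|\nabla F\|_2$ for $6\le p<\infty$.

{\rm(c)} If $v\in V$ and $-\Delta v+\nabla q=f\in L^2$, then
\[
\|\nabla^2v\|_2+\|\nabla q\|_2\lesssim\|f\|_2+\|\nabla v\|_2,\qquad \|v\|_\infty^2\lesssim\|\nabla v\|_2\|\nabla v\|_{H^1}.
\]
\end{lemma}

\begin{proof}
The domain is a finite union of sectors of opening $2\pi/3$. Each lies above a Lipschitz graph, and neighbors overlap in sets of infinite measure. Sobolev's inequality in the sectors gives (a). For (b), apply the planar Ladyzhenskaya inequality to $\sqrt r\,|F|$. Then apply the planar Sobolev inequality on unit squares and sum, using $r^{1/p}\le r^{1/6}\le r^{1/2}$. The first bound in (c) is \cite[Lemma 1]{He}, and the second is the Gagliardo--Nirenberg inequality in $\R^3$.
\end{proof}

Pressures are always normalized by $c=0$. A \emph{div-curl product} is a finite sum $h=\sum B_j\cdot\nabla f_j$ with $B_j,\nabla f_j\in L^2(\R^3)$ and $\dv B_j=0$. For a given representation we put $[h]=\sum\|B_j\|_2\|\nabla f_j\|_2$.

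\begin{lemma}\label{divcurl}
Let $q\in L^6(\Omega)$ be axisymmetric with $\nabla q\in L^2$, and let $h$ be a div-curl product that vanishes outside $\Omega$. If $qh\in L^1$, then $|\int qh|\lesssim\|\nabla q\|_2[h]$. If $h=\dv a$ with $a\in H_0^1$, then $|\int\nabla q\cdot a|\lesssim\|\nabla q\|_2[h]$.
\end{lemma}

\begin{proof}
Extend $q$ by reflection across $r=1$, and cut it off so that it vanishes for $r\le3/4$. By Poincar\'e's inequality and \eqref{ball}, its mean oscillation on balls of radius at most $1/8$ is $\lesssim\|\nabla q\|_2+\|q\|_6$. On larger balls it is $\lesssim\|q\|_6$. Thus $\|q\|_{BMO(\R^3)}\lesssim\|\nabla q\|_2$. By \cite{CLMS}, the Hardy space norm of $h$ is $\lesssim[h]$. The first claim follows from Hardy--BMO duality after truncating $q$. For the second, apply the first to $\chi_Rq$ and use $\nabla(\chi_Rq)\to\nabla q$ in $L^2$.
\end{proof}

The next lemma is the analogue of planar estimates in \cite{HSWZ1,Wa}.

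\begin{lemma}\label{lip}
Let $0\le\rho\le\rho^*$, $g\in D_0^1$ and $v\in V$ be axisymmetric, with $-\Delta v+\nabla q=\rho g$. Then for $0<\lambda\le1/4$,
\[
\|\nabla v\|_\infty\lesssim\lambda^{-1}\|\nabla v\|_2+\|\sqrt\rho\,g\|_2+\lambda\|\nabla g\|_2 .
\]
\end{lemma}

\begin{proof}
Fix a Lebesgue point $x_0\in\Omega$ of $|\nabla v|^2$. Let $\mu_k=2^{-k}\lambda$ and $B_k=B(x_0,\mu_k)\cap\Omega$, and let $D_k$ be the corresponding full discs. We use the standard local estimate for the Stokes system \cite[Sections IV.4--IV.5]{Ga}: a solution $v'$ of the homogeneous system in $B_k$ that vanishes on $\partial\Omega$ satisfies $|\nabla v'|\lesssim\mu_k^{-3/2}\|\nabla v'\|_{L^2(B_k)}$ in $B_{k+1}$.

Put $F_k=\mu_k^{-3/2}\|\rho g\|_{L^{6/5}(B_k)}$ and fix $n$. Let $v_k\in V$ solve the Stokes system with force $\rho g1_{B_k\setminus B_{k+1}}$ for $0\le k<n$, and with force $\rho g1_{B_n}$ for $k=n$. The energy estimate gives $\|\nabla v_k\|_2\lesssim\mu_k^{3/2}F_k$. Hence $|\nabla v_k|\lesssim F_k$ in $B_{k+2}$ for $k<n$. Also $v-\sum v_k$ solves the homogeneous system in $B_0$. Averaging over $B_n$, letting $n\to\infty$, and using \eqref{ball}, we get
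\[
|\nabla v(x_0)|\lesssim\lambda^{-3/2}\|\nabla v\|_{L^2(B_0)}+\sum_kF_k\lesssim\lambda^{-1}\|\nabla v\|_2+\sum_k\mu_k^{-2/3}\|\rho g\|_{L^{6/5}(D_k)} .
\]
Let $c$ be the mean of $|g|$ over $D_0$, and let $\ell^2=\int_{D_0}\rho$. Then
\[
\|\rho\|_{L^{6/5}(D_k)}\lesssim\min(\mu_k,\ell)^{5/3},\qquad \big\||g|-c\big\|_{L^{6/5}(D_k)}\lesssim\mu_k^{7/6}\big\||g|-c\big\|_{L^4(D_0)}\lesssim\mu_k^{7/6}\lambda^{1/2}\|\nabla g\|_2 .
\]
So the last sum is $\lesssim c\ell+\lambda\|\nabla g\|_2$. Finally, $c\ell\lesssim\|\sqrt\rho\,g\|_2+\lambda\|\nabla g\|_2$ by Poincar\'e's inequality in $D_0$.
\end{proof}

For a weak solution, Hardy's inequality shows that the continuity equation holds in all of $\R^3$, and we take $\rho$ weakly continuous in time.

\begin{lemma}\label{facts}
Let $(\rho,u)$ be a weak solution, axisymmetric or not.

{\rm(a)} For $a\in D_0^1$ and $t\le T$, the quantities $\|\nabla a\|_2+\|\sqrt{\rho(t)}\,a\|_2$ are uniformly equivalent. In particular, $W$ does not change if $\rho_0$ is replaced by $\rho(t)$.

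{\rm(b)} For almost every $s$, the pair $(\rho,u)(s+\cdot)$ is a weak solution with data $(\rho(s),u(s))$, and $u(s)\in W$.

{\rm(c)} If the energy inequality holds, then $\|\sqrt\rho\,(u-a)(t)\|_2\to\|\sqrt{\rho_0}(u_0-a)\|_2$ for all $a\in\Cs$, as $t\to0$ outside a null set.
\end{lemma}

\begin{proof}
For $a\in C_0^\infty$ the continuity equation gives
\begin{equation}\label{equiv}
\frac d{dt}\int\rho|a|^2=2\int\rho\,(u\cdot\nabla a)\cdot a .
\end{equation}
The right side is $\lesssim\|\rho u\|_3\|\nabla a\|_2^2$, and $\|\rho u\|_3\lesssim\|\sqrt\rho u\|_2^{1/2}\|\nabla u\|_2^{1/2}$. This proves (a), after approximating $a$ by $\chi_Ra$. Part (b) follows by using a cutoff in time in \eqref{weak}. For (c), one has $\int\rho u\cdot a\to\int\rho_0u_0\cdot a$ and $\int\rho|a|^2\to\int\rho_0|a|^2$. Since $u_0$ is a limit of such $a$, it follows that $\liminf\|\sqrt\rho u\|_2\ge\|\sqrt{\rho_0}u_0\|_2$. The energy inequality gives the opposite bound.
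\end{proof}

If $z\in L^2(0,T;W)$ and $\sqrt\rho z\in L^\infty(0,T;L^2)$, then $\|\rho z\otimes u\|_2\le\|\rho z\|_3\|u\|_6$ lies in $L^{4/3}(0,T)$. By density, \eqref{weak} therefore extends, with the usual end point terms, to test fields in $H^1(s,t;W)$ and in $H^1(s,t;L^2)\cap C([s,t];H^1_{0,\sigma})$.

The last lemma concerns the linear problem.

\begin{lemma}\label{linear}
Let $I=(s,t)\subset(0,T)$. Let $\varrho$, $b\in L^2(I;V\cap W^{1,\infty})$, $f\in L^2(I;L^2)$ and $a\in H^1_{0,\sigma}$ be axisymmetric, with $\varrho$ measurable and $0<\delta\le\varrho\le\rho^*+1$. Put $D_b=\partial_t+b\cdot\nabla$. Then
\begin{equation}\label{lin}
\varrho D_bv-\Delta v+\nabla q=\sqrt\varrho\,f,\qquad v(s)=a
\end{equation}
has a unique solution $v\in H^1(I;L^2)\cap L^2(I;H^2\cap H^1_{0,\sigma})$. It is axisymmetric, and
\begin{gather}
\frac d{d\tau}\|\nabla v\|_2^2+\|\sqrt\varrho D_bv\|_2^2\lesssim\|f\|_2^2+(1+\|\nabla b\|_2^2)\|\nabla v\|_2^2,\label{lin1}\\
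\sup_I\|\nabla v\|_2^2+\int_I\big(\|\sqrt\varrho D_bv\|_2^2+\|\nabla v\|_{H^1}^2+\|\nabla q\|_2^2\big)\le C\Big(\|\nabla a\|_2^2+\int_I\|f\|_2^2\Big).\label{lin2}
\end{gather}
The last constant depends only on $\rho^*$, $T$ and $\|\nabla b\|_{L^2(I;L^2)}$.
\end{lemma}

\begin{proof}
Existence and uniqueness follow by the method of continuity from the case $\varrho=1$, $b=0$; testing with $v_t$ gives the required bound, which depends on $\delta$. Uniqueness implies axisymmetry. Now test with $D_bv$, and note that $b\cdot\nabla v\in H^1_0$:
\[
\frac12\frac d{d\tau}\|\nabla v\|_2^2+\|\sqrt\varrho D_bv\|_2^2=\int\sqrt\varrho f\cdot D_bv-\int\nabla v:(\nabla v\nabla b)-\int\nabla q\cdot(b\cdot\nabla v).
\]
Here $\dv(b\cdot\nabla v)=\sum_i\partial_ib\cdot\nabla v_i$ is a div-curl product. By Lemmas \ref{ineq} and \ref{divcurl}, the last two terms are
\[
\lesssim\|\nabla b\|_2\|\nabla v\|_2\big(\|\nabla v\|_{H^1}+\|\nabla q\|_2\big)\lesssim\|\nabla b\|_2\|\nabla v\|_2\big(\|\sqrt\varrho D_bv\|_2+\|f\|_2+\|\nabla v\|_2\big).
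\]
Young's and Gronwall's inequalities finish the proof.
\end{proof}

Let $\rho$ be the density of an axisymmetric weak solution, and let $g$ be axisymmetric with $\sqrt\rho g\in L^2(I;L^2)$. By time reversal, Lemma \ref{linear} applies to the backward problem
\begin{equation}\label{dual}
(\rho+\delta)D_b\varphi+\Delta\varphi-\nabla q=\rho g,\qquad\varphi(t)=0,
\end{equation}
with $\|f\|_2\le\|\sqrt\rho g\|_2$. If $\delta\to0$ while $b$ stays bounded in $L^2(I;V)$, then
\begin{equation}\label{delta}
\int_I\int\big(\rho D_b\varphi\cdot z-\nabla\varphi:\nabla z-\rho g\cdot z\big)\to0\qquad\text{for all }z\in L^2(I;W).
\end{equation}
Indeed, these functionals are uniformly bounded by \eqref{lin2} and Lemma \ref{facts}(a). On the dense subspace $L^2(I;H^1_{0,\sigma})$ they equal $-\delta\iint D_b\varphi\cdot z=O(\sqrt\delta)$.

\section{A priori estimates and the proof of the main result}\label{sec3}

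Call an axisymmetric weak solution \emph{regular} if it satisfies the assertions of Theorem \ref{main}(i) up to and including \eqref{est}, with a constant in place of $\omega(t)$. Proposition \ref{exist} below provides a regular solution that satisfies \eqref{est} itself, and Proposition \ref{regular} shows that every axisymmetric weak solution is regular. Their proofs use Step 1 and Lemma \ref{flow}, and nothing else from this section. The main task here is to compare two regular solutions.

\medskip
\noindent\textbf{Proof of Theorem \ref{main}.} There are five steps.

\medskip
{\it Step 1. Weighted estimates for strong solutions.} Let the data be axisymmetric, with $u_0\in\Cs$ and with $\rho_0$ smooth, bounded away from zero, and equal to a constant $\rho_\infty$ outside a bounded set. By \cite[Theorem 1.1]{GWX}, there is a global axisymmetric solution such that, for every $T$,
\[
\rho-\rho_\infty\in C([0,T];H^2),\quad u\in L^\infty(0,T;H^2\cap H^1_{0,\sigma}),\quad u_t\in L^\infty(0,T;L^2)\cap L^2(0,T;H_0^1).
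\]

\begin{pro}\label{apriori}
This solution satisfies \eqref{energy} and \eqref{est}, with $C$ independent of $\inf\rho_0$ and of the derivatives of $\rho_0$.
\end{pro}

\begin{proof}
The energy equality is standard. Lemma \ref{lip} gives $u\in L^2(0,T;W^{1,\infty})$, so Lemma \ref{linear} applies with $\varrho=\rho$ and $b=u$. Let $v$ solve \eqref{lin} with $f=0$ and $v(0)=a$. Then $\|\nabla v\|_2\lesssim\|\nabla a\|_2$, and $u-v$ satisfies the energy equality with initial value $u_0-a$. Taking the infimum over $a$ gives $\int_0^t\|\nabla u\|_2^2\lesssim\omega(t)$. Next, multiply \eqref{lin1} for $v=u$ by $\tau$. Since $\Gamma\lesssim\|\sqrt\rho\dot u\|_2+\|\nabla u\|_2$, Gronwall's inequality yields
\begin{equation}\label{first}
t\|\nabla u\|_2^2+\int_0^t\big(\|\nabla u\|_2^2+\tau\Gamma^2\big)\lesssim\omega(t).
\end{equation}

In the equation
\[
\rho u_{tt}-\Delta u_t+\nabla P_t=-\rho_t\dot u-\rho(u_t\cdot\nabla u+u\cdot\nabla u_t)
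\]
the right side lies in $L^2(0,T;L^2)$. Lemma \ref{linear} with $b=0$, applied to difference quotients multiplied by a cutoff in time, shows that $u_{tt},\nabla P_t\in L^2_{loc}((0,T);L^2)$. We may therefore apply $\partial_t+u\cdot\nabla$ to the momentum equation and test with $\dot u\in H_0^1$. Put $d=\dv\dot u=\tr((\nabla u)^2)$. Then
\[
\dot d=2\tr(\nabla u\nabla\dot u)-2\tr((\nabla u)^3),\qquad\tr((\nabla u)^3)=3\det\nabla u .
\]
For $\Theta=\frac12\|\sqrt\rho\dot u\|_2^2-\int Pd$ we obtain
\[
\Theta'+\|\nabla\dot u\|_2^2=\int\big((\nabla u\nabla u):\nabla\dot u+\nabla u:(\nabla\dot u\nabla u)-3P\tr(\nabla u\nabla\dot u)+6P\det\nabla u\big).
\]
The functions $d$, $\tr(\nabla u\nabla\dot u)$ and $\det\nabla u=\nabla u_1\cdot(\nabla u_2\times\nabla u_3)$ are div-curl products, and $\|\nabla u\|_4^2\lesssim\Gamma\|\nabla u\|_2$. Lemma \ref{divcurl} gives
\[
\Theta'+\tfrac12\|\nabla\dot u\|_2^2\lesssim\Gamma^2\|\nabla u\|_2^2,\qquad\Big|\int Pd\Big|\lesssim\Gamma\|\nabla u\|_2^2 .
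\]
Multiply the first inequality by $\tau^2$ and integrate. By \eqref{first} and $\tau\|\nabla u\|_2^2\lesssim1$, this gives $t^2\Gamma^2+\int_0^t\tau^2\|\nabla\dot u\|_2^2\lesssim\omega(t)$. The bound for $\nabla u$ in $L^\infty$ follows from Lemma \ref{lip} with $\lambda=\frac14\sqrt{\tau/T}$.
\end{proof}

{\it Step 2. The two flows.} From now on $(\rho,u)$ and $(\br,\bu)$ are regular solutions with the same initial density, and $t\le T$. Put
\[
\kappa=\|\nabla u\|_\infty+\|\nabla\bu\|_\infty+\Gamma+\bar\Gamma .
\]
Since $\int_0^T\tau\kappa^2\lesssim1$, for every fixed $C_0$ we have
\begin{equation}\label{slow}
\exp\Big(C_0\int_s^t\kappa\Big)\le\exp\big(C\sqrt{\ln(t/s)}\big)\lesssim(t/s)^{1/8},\qquad 0<s<t.
\end{equation}
For $s,t>0$ let $X_{t,s}$ be the flow of $u$ from time $s$ to time $t$. It is bi-Lipschitz, preserves volume, commutes with rotations, and is the identity outside $\Omega$.

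\begin{lemma}\label{flow}
As $s\to0$, the maps $X_{t,s}$ and $X_{s,t}$ converge uniformly to a volume preserving homeomorphism $X_t$ and to its inverse. Moreover $|X_t-\id|\lesssim t^{1/4}$, $\rho(t)\circ X_t=\rho_0$, and $\|\sqrt{\rho_0}(u(t)\circ X_t-u_0)\|_2\to0$ as $t\to0$.
\end{lemma}

\begin{proof}
Lemma \ref{ineq}(c) gives $\|u\|_\infty\lesssim t^{-3/4}$. Hence for $s'<s<t$,
\[
|X_{s',t}-X_{s,t}|\lesssim s^{1/4},\qquad |X_{t,s'}-X_{t,s}|\le\operatorname{Lip}(X_{t,s})\,\|X_{s,s'}-\id\|_\infty\lesssim(t/s)^{1/8}s^{1/4}.
\]
This proves the convergence. For $f\in C_0^\infty$, letting $s\to0$ in $\int\rho(t)f=\int\rho(s)\,f\circ X_{t,s}$ gives $\rho(t)\circ X_t=\rho_0$. For $a\in\Cs$,
\[
\int\rho_0\,(u\circ X_t)\cdot a=\int\rho u\cdot(a\circ X_t^{-1})\to\int\rho_0u_0\cdot a .
\]
The norms converge by \eqref{energy}, and the last claim follows because $u_0\in L^2_\sigma(\rho_0)$.
\end{proof}

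Let $\Phi=X_t\circ\bX_t^{-1}$ and $\Psi=\Phi^{-1}$, so that $\rho\circ\Phi=\br$. The two displacements are $\xi=\Phi-\id$ and $\eta=\Psi-\id$, and $\eta\circ\Phi=-\xi$. Put
\[
G=\nabla\xi,\quad K=(\nabla\eta)\circ\Phi,\quad M=(\nabla u)\circ\Phi,\quad\bM=\nabla\bu,\quad y=\|G\|_2^2+\|K\|_2^2 .
\]
Let $D=\partial_t+\bu\cdot\nabla$ denote the derivative along $\bX$.

\begin{lemma}\label{Phi}
{\rm(a)} $\|G\|_p+\|K\|_p\lesssim t^{1/p}$ for $p=2,4$.

{\rm(b)} $G+K=-GK$, and
\begin{equation}\label{DG}
DG=M-\bM+MG-G\bM,\qquad DK=\bM-M-KM+\bM K .
\end{equation}

{\rm(c)} The columns of $K$ and of $G\circ\Psi$ are divergence free. Both $\dv\xi$ and $\dv\eta$ are div-curl products, with $[\dv\xi]+[\dv\eta]\lesssim y$.
\end{lemma}

\begin{proof}
The bi-Lipschitz maps $\Phi^s=X_{t,s}\circ\bX_{s,t}$ satisfy $D\Phi^s=u\circ\Phi^s$ and $\Phi^s|_{t=s}=\id$. So $\nabla\Phi^s-I$ solves the first equation in \eqref{DG}, with $\Phi^s$ in place of $\Phi$. For $p=2,4$ we have $\|\nabla u\|_p+\|\nabla\bu\|_p\lesssim\tau^{1/p-1}$. By \eqref{slow},
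\[
\|\nabla\Phi^s-I\|_p\lesssim\int_s^t(t/\tau)^{1/8}\tau^{1/p-1}\,d\tau\lesssim t^{1/p}.
\]
Let $s\to0$, and then exchange the two solutions. This proves (a). It also gives $\det\nabla\Phi=1$, by weak continuity of the determinant in $W^{1,4}_{loc}$.

Since $\Phi\in W^{1,4}_{loc}$ preserves volume, smooth approximation gives the chain rule for $f\circ\Phi$ whenever $f\in W^{1,2}_{loc}$. The same holds for $\Psi$. In particular $I+K=(I+G)^{-1}$, that is, $G+K=-GK$. Differentiating $\Phi_t\circ\bX_{t,s}=X_{t,s}\circ\Phi_s$ in $x$ and then in $t$ gives the first equation in \eqref{DG}. The second follows by inversion.

For $f\in C_0^\infty(\R^3)$ we have $0=\int\partial_j(f\circ\Psi)=\int\partial_kf\,(I+K)_{kj}$. So the columns of $K$ are divergence free, and by symmetry so are those of $G\circ\Psi$. Let $m(G)=\frac12\sum_{i,j}(\partial_i\xi_i\partial_j\xi_j-\partial_j\xi_i\partial_i\xi_j)$. As $\det(I+G)=1$, the trace of $I+K$ is the sum of the principal $2\times2$ minors of $I+G$. This means $\tr K=2\tr G+m(G)$. Together with $G+K=-GK$ it gives
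\[
3\dv\xi=-m(G)-\tr(GK).
\]
Each term of $m(G)$ is the product of $\nabla\xi_i$ with the divergence free field $\partial_j\xi_j\,\mathbf e_i-\partial_i\xi_j\,\mathbf e_j$. Also $\tr(GK)=\sum_i\nabla\xi_i\cdot K_{\cdot i}$. This proves (c) for $\xi$, and the case of $\eta$ is symmetric.
\end{proof}

{\it Step 3. Estimate for the gradient of the displacement.} Let $U=u\circ\Phi$ and $w=U-\bu$. Then $w=D\xi$ and $Dw=\dot u\circ\Phi-\dot{\bu}$. Define
\[
e(t)=\|\sqrt{\br}\,w\|_2=\|\sqrt{\rho_0}(u\circ X_t-\bu\circ\bX_t)\|_2,\qquad Z(t)=\sup_{0<\tau\le t}\frac1\tau\int_0^\tau e^2 .
\]
Both functions are bounded, and $e(t)\to e_0=\|\sqrt{\rho_0}(u_0-\bu_0)\|_2$ as $t\to0$ by Lemma \ref{flow}.

\begin{pro}\label{disp}
For $0<\theta\le1$ one has $y(t)\lesssim t\big(\theta e(t)^2+\theta^{-1}Z(t)\big)$.
\end{pro}

\begin{proof}
We first check that $\xi$ and $\eta$ are admissible test fields. The momentum equation and Lemma \ref{facts}(a) give
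\begin{equation}\label{test}
\int\rho\dot u\cdot(a_1+a_2)+\int\nabla u:\nabla(a_1+a_2)=-\int\nabla P\cdot a_2,\qquad a_1\in W,\ a_2\in H_0^1,
\end{equation}
and likewise for $\bu$. If $Y$ preserves volume, then
\begin{equation}\label{maxf}
\|f\circ Y-f\|_2\lesssim\|Y-\id\|_\infty\|\nabla f\|_2 .
\end{equation}
This follows from $|f(x)-f(x')|\lesssim|x-x'|\big(\mathcal M\nabla f(x)+\mathcal M\nabla f(x')\big)$, where $\mathcal M$ is the maximal function. Now
\[
\xi(t)=\int_0^t(u\circ X_\tau-\bu\circ\bX_\tau)\circ\bX_t^{-1}\,d\tau .
\]
By \eqref{maxf} and Lemma \ref{Phi}(a), $\xi=a_1+a_2$ with $a_1=\int_0^t(u-\bu)\,d\tau\in W$ and $a_2\in H_0^1$. Moreover $\dv a_2=\dv\xi$. The field $\eta$ has a similar decomposition.

Test the equation for $\bu$ with $\xi$ and the equation for $u$ with $\eta$. By Lemmas \ref{divcurl} and \ref{Phi}(c), both pressure terms are $O(\kappa y)$. Change variables by $\Phi$ in the second identity and add the two. This gives
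\begin{equation}\label{sum}
\int(\bM:G+M:K)=\int\br\,Dw\cdot\xi+O(\kappa y).
\end{equation}
On the other hand, \eqref{DG} gives $\frac12y'=\int(G-K):(M-\bM)+O(\kappa y)$, and
\[
(G-K):(M-\bM)=-2(\bM:G+M:K)+(G+K):(M+\bM).
\]
The last term contributes $O(\kappa y)$, because $G+K=-GK$. Since $\int\br Dw\cdot\xi=\frac d{dt}\int\br w\cdot\xi-e^2$, we conclude that
\begin{equation}\label{key}
\frac d{dt}\Big(y+4\int\br\,w\cdot\xi\Big)\le4e^2+C\kappa y .
\end{equation}

We have $\|\sqrt{\br}\xi\|_2\le\int_0^te\le tZ^{1/2}$, and $y\lesssim t$ by Lemma \ref{Phi}(a). Integrating \eqref{key} from $0$ gives
\[
y\le F+CJ,\qquad F(t)=4t\big(eZ^{1/2}+Z\big),\qquad J(t)=\int_0^t\kappa y .
\]
Thus $J'\le\kappa F+C\kappa J$. Also $J(s)\lesssim\int_0^s\tau\kappa\lesssim s$, so $s^{-1/8}J(s)\to0$ as $s\to0$. Gronwall's inequality on $(s,t)$, \eqref{slow} and the Cauchy--Schwarz inequality now yield
\[
J(t)\lesssim\int_0^t(t/\tau)^{1/8}\kappa F\,d\tau\lesssim\Big(\int_0^t\tau\kappa^2\Big)^{1/2}\Big(t\int_0^t(e^2Z+Z^2)\Big)^{1/2}\lesssim tZ(t).
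\]
Hence $y\lesssim t(eZ^{1/2}+Z)$, and the claim follows from Young's inequality.
\end{proof}

{\it Step 4. Estimate for the velocity by duality.} Put $\gamma=\|\nabla u\|_2^2+\tau\Gamma^2$. Then $\int_0^T\gamma\lesssim1$ and $\tau\gamma\lesssim1$.

\begin{pro}\label{duality}
It holds that
\[
\int_0^te^2\lesssim te_0^2+\Big(\int_0^t\kappa\sqrt y\Big)^2+\int_0^t\gamma y .
\]
\end{pro}

\begin{proof}
Fix $0<s<t$ and let $\Lambda^2=\int_s^te^2$. Let $(\varphi,q)$ solve \eqref{dual} on $(s,t)$ with density $\br$, drift $b=\bu$ and $g=w$; these are axisymmetric. By \eqref{lin2}, uniformly in $s$ and $\delta$,
\begin{equation}\label{phib}
\sup_{(s,t)}\|\nabla\varphi\|_2^2+\int_s^t\big(\|\sqrt{\br}D\varphi\|_2^2+\|\nabla\varphi\|_{H^1}^2+\|\nabla q\|_2^2\big)\lesssim\Lambda^2 .
\end{equation}
Integration along $\bX$ gives $\|\sqrt{\br}\varphi(s)\|_2\lesssim\sqrt t\,\Lambda$.

Let $\psi=\varphi\circ\Psi$. Then $(\nabla\psi)\circ\Phi=\nabla\varphi(I+K)$ and $\nabla U=M(I+G)$. By Lemmas \ref{ineq}(b) and \ref{Phi}(a), at time $\tau$,
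\begin{equation}\label{psi}
\begin{aligned}
\|\nabla\psi\|_2&\le\|\nabla\varphi\|_2+\|\nabla\varphi\|_4\|K\|_4\lesssim\|\nabla\varphi\|_2+\sqrt\tau\,\|\nabla\varphi\|_{H^1},\\
\|\nabla U\|_2&\le\|\nabla u\|_2+\|\nabla u\|_4\|G\|_4\lesssim\sqrt\gamma .
\end{aligned}
\end{equation}
Thus $\psi\in H_0^1$, and $U-u\in H_0^1$ by \eqref{maxf}. Since $\dv\varphi=\dv u=0$,
\[
\dv\psi=-\tr\big(\nabla\psi\,(G\circ\Psi)\big),\qquad\dv(U-u)=-\tr(\nabla U\,K).
\]
By Lemma \ref{Phi}(c) these are div-curl products, so Lemma \ref{divcurl} gives
\begin{equation}\label{press}
\Big|\int\nabla P\cdot\psi\Big|\lesssim\Gamma\|\nabla\psi\|_2\sqrt y,\qquad\Big|\int\nabla q\cdot(U-u)\Big|\lesssim\|\nabla q\|_2\sqrt{\gamma y}.
\end{equation}

Test \eqref{dual} with $w=(u-\bu)+(U-u)$, using \eqref{delta} for the first part. As $\delta\to0$,
\[
\Lambda^2=\int_s^t\!\!\int\big(\br D\varphi\cdot w-\nabla\varphi:\nabla w-\nabla q\cdot(U-u)\big)+o(1).
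\]
Integrate the first term by parts along $\bX$. By \eqref{test} for $u$ with $\psi$, and for $\bu$ with $\varphi$,
\[
-\int\br Dw\cdot\varphi=-\int\rho\dot u\cdot\psi+\int\br\dot{\bu}\cdot\varphi=\int\big((M-\bM):\nabla\varphi+M:(\nabla\varphi K)+\nabla P\cdot\psi\big).
\]
Since $\nabla w=M-\bM+MG$, the terms with $M-\bM$ cancel, and
\[
\Lambda^2=-\int\br\,w\cdot\varphi\,\Big|_{\tau=s}+\int_s^t\!\!\int\big(M:(\nabla\varphi K)-(MG):\nabla\varphi+\nabla P\cdot\psi-\nabla q\cdot(U-u)\big)+o(1).
\]
By \eqref{phib}--\eqref{press}, after letting $\delta\to0$,
\[
\Lambda^2\lesssim\Lambda\Big(\sqrt t\,e(s)+\int_s^t\kappa\sqrt y+\Big(\int_s^t\gamma y\Big)^{1/2}\Big).
\]
Letting $s\to0$ finishes the proof.
\end{proof}

{\it Step 5. Conclusion.} Proposition \ref{disp} and the Cauchy--Schwarz inequality give
\[
\Big(\int_0^t\kappa\sqrt y\Big)^2+\int_0^t\gamma y\lesssim\theta\int_0^te^2+\frac t\theta\int_0^t(\tau\kappa^2+\gamma)Z\,d\tau .
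\]
Insert this in Proposition \ref{duality}, and fix $\theta$ small enough to absorb the first term. Then
\[
Z(t)\lesssim e_0^2+\int_0^t(\tau\kappa^2+\gamma)Z\,d\tau .
\]
As $\tau\kappa^2+\gamma$ is integrable, Gronwall's inequality gives $Z\lesssim e_0^2$, which is \eqref{stab}. If $u_0=\bu_0$, then $e=0$, and $y=0$ by Proposition \ref{disp}. Hence $\Phi=\id$, $\rho=\br$ and $u=\bu+D\xi=\bu$.

It remains to prove the decay. Let $N=\|\nabla u\|_2^2$. Taking $a_1=u_t$ and $a_2=0$ in \eqref{test} gives
\[
\tfrac12N'+\|\sqrt\rho\dot u\|_2^2\lesssim\|\sqrt\rho\dot u\|_2\|u\|_6\|\nabla u\|_3\lesssim\|\sqrt\rho\dot u\|_2\,N^{3/4}\big(\|\sqrt\rho\dot u\|_2+N^{1/2}\big)^{1/2}.
\]
So $N'\lesssim N^2+N^3$, with a constant independent of $T$. Applying \eqref{est} on $(t-1,t)$ shows that $N$ is bounded for $t\ge1$. Thus $(tN)'\le N+CN\cdot tN$ for $t\ge1$. Since $N$ is integrable on $(0,\infty)$, $tN$ is bounded. \qed

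\section{Existence and regularity of weak solutions in the exterior domain}\label{sec4}

We first pass to the limit in Step 1.

\begin{pro}\label{exist}
For the data of Theorem \ref{main} there is a regular solution that satisfies \eqref{est}.
\end{pro}

\begin{proof}
Let $j_n$ be a radial mollifier of scale $1/n$, and put
\[
\rho_0^n=\chi_n(j_n*\rho_0+1/n)+(1-\chi_n)(\rho^*+1).
\]
Choose axisymmetric $u_0^n\in\Cs$ with $\|\sqrt{\rho_0}(u_0^n-u_0)\|_2\to0$. After passing to a subsequence of the densities and relabelling, we may assume $\int|\rho_0^n-\rho_0||u_0^n|^2\to0$. The corresponding functions $\omega^n$ then satisfy $\limsup\omega^n\le\omega$. Let $(\rho^n,u^n)$ be the solutions of Step 1.

Since $\rho_0^n\ge j_n*\rho_0$ and $\|a(\cdot+h)-a\|_2\le|h|\|\nabla a\|_2$, we have $\int\rho_0|a|^2\lesssim\int\rho_0^n|a|^2+\|\nabla a\|_2^2$. By Lemma \ref{facts}(a) and Proposition \ref{apriori}, $u^n$ is therefore bounded in $L^2(0,T;W)$. Writing $u^n_t=\dot u^n-u^n\cdot\nabla u^n$ and using Lemma \ref{ineq}, we see that it is also bounded in $H^1(s,T;W)$ for every $s>0$. A subsequence converges weakly in these spaces, and strongly in $C([s,T];L^2_{loc})$ and $L^1(0,T;L^2_{loc})$. The stability theorem for transport equations with Sobolev velocity \cite{DL} gives $\rho^n\to\rho$ in $C([0,T];L^p_{loc})$ for all $p<\infty$.

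As $\rho^nu^n\otimes u^n$ is bounded in $L^\infty(0,T;L^1)$, we can pass to the limit in \eqref{weak}. The pointwise form of the momentum equation, the estimate \eqref{est} and the energy inequality follow by weak convergence and lower semicontinuity. Testing with $u$ gives the energy equality on $(s,t)$. Lemma \ref{facts}(c) allows us to let $s\to0$.
\end{proof}

\begin{pro}\label{ws}
Under the assumptions of Theorem \ref{three}, every weak solution $(\rho,u)$ that satisfies the energy inequality coincides with the solution $(\br,\bu)$ of Proposition \ref{exist}.
\end{pro}

\begin{proof}
Let $z=u-\bu$ and $E(t)^2=\operatorname{ess\,sup}_{(0,t)}\|\sqrt\rho z\|_2^2+\int_0^t\|\nabla z\|_2^2$. On $(s,t)$, test the momentum equation for $u$ with $\bu$, the continuity equation for $\rho$ with $|\bu|^2/2$, and the momentum equation for $\bu$ with $z$. Combine these with the energy inequality and Lemma \ref{facts}(c). For almost every $t$, as $s\to0$ outside a null set,
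\begin{equation}\label{rel}
\frac12\|\sqrt\rho z\|_2^2\Big|_s^t+\int_s^t\|\nabla z\|_2^2\le o(1)-\int_s^t\!\!\int\big(\rho(z\cdot\nabla\bu)\cdot z+(\rho-\br)\dot{\bu}\cdot z\big).
\end{equation}
Let $\av v$ be the root mean square of $|v|$ over the circles around the axis. It is axisymmetric and $|\nabla\av v|\le\av{\nabla v}$, so Lemma \ref{ineq}(b) applies to it. For $f\in C_0^\infty$, test both continuity equations with $f\circ\bX_{t,\tau}$. Since $\bX_{t,\tau}$ preserves volume and commutes with rotations,
\begin{equation}\label{drho}
\Big|\int(\rho-\br)(t)f\Big|=\Big|\int_0^t\!\!\int\rho z\cdot\nabla(f\circ\bX_{t,\tau})\Big|\le\|\av{\nabla f}\|_{p'}\int_0^t\operatorname{Lip}(\bX_{t,\tau})\,\|\av{\rho z}\|_p\,d\tau .
\end{equation}
We apply this to $f=\dot{\bu}\cdot z$. This is allowed because $C_0^\infty(\Omega)$ is dense in $D_0^1\cap L^2(\rho_0\,dx)$. By \eqref{drho}, $z=0$ implies $\rho=\br$.

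{\it Case 1: $\omega(t)=O(t^\alpha)$.} We may assume $\alpha\le1$. Choose $k\ge6$ with $\beta=1/(k-2)<\alpha/2$, and let $1/p=1/2-1/k$. Summing \eqref{est} over dyadic intervals gives
\[
\int_0^T\big(\|\nabla\bu\|_\infty+\tau^{2-2\beta}\|\nabla\dot{\bu}\|_2^2\big)d\tau<\infty .
\]
For $v\in D_0^1$ and axisymmetric $a\in D_0^1$, H\"older's inequality and Lemma \ref{ineq}(b) give
\[
\|\av{\rho v}\|_p\le C\|\sqrt\rho v\|_2^{1-2\beta}\|\nabla v\|_2^{2\beta},\qquad\|\av{\nabla(a\cdot v)}\|_{p'}\le C\|\nabla a\|_2\|\nabla v\|_2 .
\]
Using these bounds in \eqref{equiv} for both solutions, we get $|\int(\rho-\br)|a|^2|\le Ct^{1-\beta}\|\nabla a\|_2^2$ for axisymmetric $a$. Take $a=\bu(t)-a_0$ with $a_0\in\Cs$ axisymmetric. Since $\|\nabla\bu\|_2^2\le Ct^{\alpha-1}$, the right side tends to zero as $t\to0$. With Lemma \ref{facts}(c) and $a_0\to u_0$, this shows that $E$ is finite and that $\|\sqrt\rho z(s)\|_2\to0$. Now \eqref{rel} and \eqref{drho} give
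\[
E(t)^2\le C\int_0^t\big(\|\nabla\bu\|_\infty E^2+\tau^{1-\beta}\|\nabla\dot{\bu}\|_2\,E\,\|\nabla z\|_2\big)d\tau .
\]
Young's and Gronwall's inequalities yield $E=0$.

{\it Case 2: $\inf\rho_0>0$.} We follow the planar argument of \cite{HSWZ2}. Both densities stay above $\inf\rho_0$ by \cite{DL}. So $E$ is finite, and $\|z(s)\|_2\to0$ by Lemma \ref{facts}(c). By Lemma \ref{ineq}(b), the norm of $\av z$ in $L^4(0,t;L^4)$ is at most $CE(t)$. Take $p=4$ in \eqref{drho}, and let $h(t)$ be the time integral on its right side. By \eqref{slow} and Minkowski's inequality, $\|h/\tau\|_{L^4(0,t)}\le CE(t)$. The integral in \eqref{rel} is thus bounded by
\[
C\int_0^t\Big(\|\nabla\bu\|_2\|\av z\|_4^2+\frac h\tau\big(\|\tau\nabla\dot{\bu}\|_2\|\av z\|_4+\|\tau\dot{\bu}\|_4\|\nabla z\|_2\big)\Big)d\tau\le C\omega(t)^{1/2}E(t)^2 .
\]
Hence $z=0$ on a short time interval. Restart from a time $s$ in this interval as in Lemma \ref{facts}(b). Since $u(s)\in W$, Case 1 applies from then on.
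\end{proof}

\begin{pro}\label{regular}
Every axisymmetric weak solution is regular.
\end{pro}

\begin{proof}
We first prove the energy inequality. Regard \eqref{weak} on $(0,T)$ as a linear equation for $z$, with $(\rho,u)$ given. Choose smooth, compactly supported, divergence free, axisymmetric fields $b_n$ with $b_n\to u$ in $L^2(0,T;V)$.

Let $a\in\Cs$ be axisymmetric. Let $v_n$ solve \eqref{lin} with $\varrho=\rho+1/n$, $b=b_n$, $f=0$ and $v_n(0)=a$. By \eqref{lin2}, $\nabla v_n$ is bounded in $L^4(0,T;L^3)$. So $R_n=(u-b_n)\cdot\nabla v_n\to0$ in $L^{4/3}(0,T;L^2)$. The continuity equation gives
\[
\frac12\frac d{dt}\int\varrho|v_n|^2+\|\nabla v_n\|_2^2=\int\rho v_n\cdot R_n .
\]
Thus $v_n$ is bounded in $L^2(0,T;W)$, and a weak limit solves \eqref{weak} with $z_0=a$ and satisfies the energy inequality. Letting $a\to u_0$, we obtain an axisymmetric solution $v$ of \eqref{weak} with $z_0=u_0$ that satisfies the energy inequality.

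The difference $z=u-v$ solves \eqref{weak} with $z_0=0$. Let $\varphi_n$ solve \eqref{dual} on $(0,T)$ with $\delta=1/n$, $b=b_n$ and $g=z$. As before, $(u-b_n)\cdot\nabla\varphi_n\to0$ in $L^{4/3}(0,T;L^2)$. Using $\varphi_n$ in \eqref{weak} and applying \eqref{delta}, we get
\[
0=\int_0^T\!\!\int\big(\rho z\cdot(D_{b_n}\varphi_n+(u-b_n)\cdot\nabla\varphi_n)-\nabla z:\nabla\varphi_n\big)\longrightarrow\int_0^T\!\!\int\rho|z|^2 .
\]
So $\rho z=0$, and then \eqref{weak} forces $\nabla z=0$. Hence $u=v$ satisfies the energy inequality.

By Lemma \ref{facts}(b), the same argument gives the energy inequality starting from almost every $s>0$, and $u(s)\in W$. Case 1 of Proposition \ref{ws}, with $\alpha=1$, shows that on $(s,\infty)$ the pair $(\rho,u)$ is the solution of Proposition \ref{exist} with data $(\rho(s),u(s))$. So it satisfies the energy equality from time $s$. It also satisfies \eqref{est} with time measured from $s$ and with a right side independent of $s$. Let $s\to0$, and use monotone convergence and Lemma \ref{facts}(c).
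\end{proof}

This completes the proof of Theorem \ref{main}. Theorem \ref{three} is Proposition \ref{ws}.

\begin{proof}[Proof of Theorem \ref{plane}]
The geometry and the symmetry were used only in Lemmas \ref{ineq}--\ref{lip} and in the existence theorem quoted in Step 1. In a bounded smooth planar domain, Lemma \ref{ineq} is classical for all functions. Lemma \ref{divcurl} follows by extending $q$ to $H^1(\R^2)\subset BMO(\R^2)$. For Lemma \ref{lip}, apply the proof above in $\Omega\times\R$ to fields that do not depend on $x_3$, with $\lambda$ below a constant depending on $\Omega$. Global solutions with the regularity used in Step 1 are given by \cite{HW}, with zero magnetic field.

Two algebraic identities become simpler: $\tr((\nabla u)^3)=0$ in Proposition \ref{apriori}, and $\dv\xi=-\det\nabla\xi$ in Lemma \ref{Phi}(c). In Proposition \ref{ws} one takes $\av v=|v|$. All other steps are unchanged, with constants that also depend on $\Omega$.
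\end{proof}

\begin{thebibliography}{99}

\bibitem{AKM} S. N. Antontsev, A. V. Kazhikhov and V. N. Monakhov, \emph{Boundary Value Problems in Mechanics of Nonhomogeneous Fluids}, North-Holland, 1990.

\bibitem{BLNNT} C. Bardos, M. C. Lopes Filho, D. Niu, H. J. Nussenzveig Lopes and E. S. Titi, Stability of two-dimensional viscous incompressible flows under three-dimensional perturbations and inviscid symmetry breaking, SIAM J. Math. Anal. 45 (2013), 1871--1885.

\bibitem{CK} H. J. Choe and H. Kim, Strong solutions of the Navier--Stokes equations for nonhomogeneous incompressible fluids, Comm. Partial Differential Equations 28 (2003), 1183--1201.

\bibitem{CLMS} R. Coifman, P.-L. Lions, Y. Meyer and S. Semmes, Compensated compactness and Hardy spaces, J. Math. Pures Appl. 72 (1993), 247--286.

\bibitem{DM} R. Danchin and P. B. Mucha, The incompressible Navier--Stokes equations in vacuum, Comm. Pure Appl. Math. 72 (2019), 1351--1385.

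\bibitem{De} B. Desjardins, Regularity results for two-dimensional flows of multiphase viscous fluids, Arch. Rational Mech. Anal. 137 (1997), 135--158.

\bibitem{DL} R. J. DiPerna and P.-L. Lions, Ordinary differential equations, transport theory and Sobolev spaces, Invent. Math. 98 (1989), 511--547.

\bibitem{Ga} G. P. Galdi, \emph{An Introduction to the Mathematical Theory of the Navier--Stokes Equations: Steady-State Problems}, 2nd ed., Springer, 2011.

\bibitem{GWX} Z. Guo, Y. Wang and C. Xie, Global strong solutions to the inhomogeneous incompressible Navier--Stokes system in the exterior of a cylinder, arXiv:2004.00236.

\bibitem{HSWZ1} T. Hao, F. Shao, D. Wei and Z. Zhang, On the density patch problem for the 2-D inhomogeneous Navier--Stokes equations, arXiv:2406.07984.

\bibitem{HSWZ2} T. Hao, F. Shao, D. Wei and Z. Zhang, Global well-posedness of inhomogeneous Navier--Stokes equations with bounded density, arXiv:2406.19907.

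\bibitem{He} J. G. Heywood, The Navier--Stokes equations: on the existence, regularity and decay of solutions, Indiana Univ. Math. J. 29 (1980), 639--681.

\bibitem{Ho} D. Hoff, Uniqueness of weak solutions of the Navier--Stokes equations of multidimensional, compressible flow, SIAM J. Math. Anal. 37 (2006), 1742--1760.

\bibitem{HW} X. Huang and Y. Wang, Global strong solution to the 2D nonhomogeneous incompressible MHD system, J. Differential Equations 254 (2013), 511--527.

\bibitem{La} O. A. Ladyzhenskaya, \emph{The Mathematical Theory of Viscous Incompressible Flow}, 2nd ed., Gordon and Breach, 1969.

\bibitem{Li} P.-L. Lions, \emph{Mathematical Topics in Fluid Mechanics, Vol. 1: Incompressible Models}, Oxford University Press, 1996.

\bibitem{LL} J. Liu and M. Liu, Global well-posedness and large time behavior of 3D incompressible inhomogeneous magnetohydrodynamic equations in the exterior of a cylinder, arXiv:2509.06293.

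\bibitem{LSZ} B. L\"u, X. Shi and X. Zhong, Global existence and large time asymptotic behavior of strong solutions to the Cauchy problem of 2D density-dependent Navier--Stokes equations with vacuum, Nonlinearity 31 (2018), 2617--2632.

\bibitem{Si} J. Simon, Nonhomogeneous viscous incompressible fluids: existence of velocity, density, and pressure, SIAM J. Math. Anal. 21 (1990), 1093--1117.

\bibitem{SV} S. \v Skondri\'c and A. Violini, On Lions' density patch problem at a critical level of regularity, arXiv:2604.16017.

\bibitem{Vi} A. Violini, $L^2(\R^2)$ well-posedness and logarithmic Lipschitz regularity for the density patch problem, arXiv:2607.10676.

\bibitem{Wa} H. Wang, Global existence and uniqueness of Lions' weak solutions for the 2D inhomogeneous Navier--Stokes equations in bounded domains, arXiv:2610.41637.

\end{thebibliography}

\end{document}
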